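# The distributed Lovász Local Lemma in nearly optimal time, up to Shearer's bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chang and Pettie conjectured that the Lovász Local Lemma (LLL) under a polynomial criterion can be solved in $O(\log\log n)$ randomized LOCAL rounds on bounded-degree graphs. We prove this up to a factor $(\log\log\log n)^{O(1)}$. We also give a deterministic algorithm with $\log n\,(\log\log n)^{O(1)}$ rounds. Both bounds match the known lower bounds up to these lower-order factors, whereas the previous bounds were $\widetilde O(\log^3\log n)$ and $\widetilde O(\log^3 n)$. We then obtain the same running times under the classical criterion $ep(d+1)\le 1$, and more generally under Shearer's criterion with any constant slack, including its lopsided variable version.

## 1. Introduction

### 1.1 The problem

An *instance* consists of independent random variables with finite ranges, a graph $G=(V,E)$, and a bad event $A_v$ for each node $v$. The graph has at most $n$ nodes and maximum degree at most $d$, where $d\ge2$. Each event depends on a specified set of variables, and events that share a variable are adjacent. We write $p$ for an upper bound on the probabilities $\Pr(A_v)$.

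In the LOCAL model, nodes exchange arbitrary messages along the edges of $G$ in synchronous rounds, and local computation is free. Node $v$ knows $A_v$, the distributions of its variables, and the global parameters. It has a unique identifier in $[L]$, where $L=n^{O(1)}$ unless stated otherwise. The nodes must agree on values of the variables for which no bad event occurs.

Logarithms are base 2, $n$ is large, and $\widetilde O(f)$ means $f\cdot(\log f)^{O(1)}$. Randomized algorithms must succeed with probability $1-n^{-\gamma}$, for any fixed $\gamma$.

### 1.2 Previous results

Even for constant $d$, the problem needs $\Omega(\log\log n)$ randomized rounds [BFH+] and $\Omega(\log n)$ deterministic rounds [CKP]. Chang and Pettie [CP] showed that the LLL is complete for the locally checkable problems that have sublogarithmic randomized algorithms on bounded-degree graphs. They conjectured that $O(\log\log n)$ rounds suffice when $d$ is bounded and $pd^c<1$ for a large constant $c$. The conjecture is known for tree-structured instances [CHL+].

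**Polynomial criteria.** For bounded $d$, the best deterministic bound was $\widetilde O(\log^3n)$. It comes from derandomizing an $O(\log n)$-round algorithm [MT, CPS] by network decomposition [GHK, RG, GG]. This method has an inherent cost of about $\log^2 n$, and breaking that barrier is singled out as a major open problem in [FHJM]. The best randomized bound was $\widetilde O(\log^3\log n)$, by the algorithm of Fischer and Ghaffari [FG] with the corrected analysis of [GHMN]. Recently, Flin, Ghaffari, Halldórsson, Maus and Nolin [FGH+] obtained $(\log\log n)^{O(1)}$ rounds for all $d$ when $pd^{1000}<1$.

**Tight criteria.** Under $ep(d+1)\le1$ and for bounded $d$, resampling takes $O(\log n)$ rounds [MT, CPS]. To my knowledge no sublogarithmic algorithm was known. Davies-Peck [Dav] lists reaching Shearer's criterion as an open problem. For the lopsided variable LLL, Harris [Har] gave an $O(\log^3 n)$-round algorithm for all degrees, under constant slack.

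### 1.3 New results

**Theorem 1.** There is an absolute constant $C$ such that the following hold for all $d$.

(a) If $p\le(d+1)^{-18}$, the instance can be solved deterministically in
$$O\big(d^C(\log n+\log^*L)(\log\log n)^C\big)$$
rounds. Here $L$ is arbitrary, and $n$ need only bound the size of each connected component.

(b) If $p\le(d+1)^{-30}$, the instance can be solved by a randomized algorithm in
$$O\big(d^C\log\log n\,(\log\log\log n)^C\big)$$
rounds.

For the second theorem, let $G_0$ be one of the following graphs on $V$.

- *Standard case:* $G_0=G$.
- *Lopsided case:* each event is a conjunction of conditions "variable $=$ value", and $G_0$ joins two events when they demand different values of some variable.

For $S\subseteq V$ put $Z_S(x)=\sum_I\prod_{v\in I}(-x_v)$, where $I$ ranges over the subsets of $S$ that are independent in $G_0$. *Shearer's region* is the set of $x\ge0$ with $Z_S(x)>0$ for all $S$. The instance *has slack* $\varepsilon$ if the vector $((1+\varepsilon)\Pr(A_v))_v$ lies in this region. For abstract events, Shearer's criterion is the best possible one in terms of the graph and the probabilities [She].

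**Theorem 2.** Fix $d$ and $\varepsilon>0$. In both the standard and the lopsided case, instances with slack $\varepsilon$ can be solved in $\widetilde O(\log n)$ deterministic rounds and in $\widetilde O(\log\log n)$ randomized rounds.

The theorem covers $ep(d+1)\le1$. Indeed, with $1+\varepsilon=e/(1+1/d)^d$ we have $(1+\varepsilon)p\le d^d/(d+1)^{d+1}$, which implies Shearer's condition.

| Bounded degree | Previous | This paper | Lower bound |
|---|---|---|---|
| Deterministic | $\widetilde O(\log^3 n)$ | $\widetilde O(\log n)$ | $\Omega(\log n)$ |
| Randomized, polynomial criterion | $\widetilde O(\log^3\log n)$ | $\widetilde O(\log\log n)$ | $\Omega(\log\log n)$ |
| Randomized, $ep(d+1)\le 1$ | $O(\log n)$ | $\widetilde O(\log\log n)$ | $\Omega(\log\log n)$ |

These bounds determine a whole complexity class up to lower-order factors.

**Corollary 3.** Suppose a locally checkable labeling problem on bounded-degree graphs has randomized complexity $o(\log n)$. Then either it is solvable deterministically in $O(\log^*n)$ rounds, or it has deterministic complexity $(\log n)^{1+o(1)}$ and randomized complexity $(\log\log n)^{1+o(1)}$.

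For example, no such problem has randomized complexity $\Theta((\log\log n)^\alpha)$ with $\alpha>1$.

**What is not proved.** The exact bound $O(\log\log n)$ remains open. Theorem 1 depends polynomially on $d$, so it does not supersede [FGH+] for large degrees.

### 1.4 Ideas and credit

Theorem 1 derandomizes the shattering process of Beck [Bec], Molloy and Reed [MR], and [FG]. We do not need the unsolved components to be small. It is enough that they are small inside balls of radius $(\log\log n)^{O(1)}$. Related localizations underlie the amplification arguments of [FG, GHK, FGH+].

This gives a potential function whose terms each involve $O(\log n)$ nearby bits. The main new tool, Lemma 7, rounds such a potential in a number of steps that is linear in the number of bits per term and only polylogarithmic in the size of a ball. By comparison, the local rounding framework of [FGG+] handles pairwise terms.

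The lemma combines two classical objects: lossless expanders [CRVW], also used in distributed coloring in [FK], and the resilience of majority against small coalitions [BL].

Theorem 2 needs a new shattering argument. It starts from witness DAGs of intermediate size, as in [MT, CGH, HH]. Around each failure it then re-randomizes the resampling table at a rate that decreases slowly with the distance.

## 2. Preliminaries

Put $\Lambda=d+1\ge3$, and let $\Gamma(v)$ be the closed neighborhood of $v$ in $G$. A ball of radius $r$ has at most $\Lambda^r$ nodes. The graph $G^r$ joins nodes at distance at most $r$.

An instance is in *node form* on $G$ if each node $u$ holds one variable $X_u$ and $A_v$ depends only on $(X_u)_{u\in\Gamma(v)}$. Any instance can be put in node form by giving each variable to the node of least identifier whose event uses it. Conversely, a node-form instance on $G$ is an ordinary instance on $G^2$. We prove Theorem 1 for all node-form instances.

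We use two known results.

**Fact 4** [Lin]. A graph of maximum degree $\Delta$ can be properly colored with $O(\Delta^2)$ colors in $O(\log^*L)$ deterministic rounds.

**Fact 5** [MT, GHK, RG]. Consider ordinary instances with at most $m$ nodes and identifiers in $[m^3]$ that satisfy
$$\sum_{u\in\Gamma(v)}\Pr(A_u)\le \tfrac18\qquad\text{for all }v.\tag{1}$$
They can be solved deterministically in $(\log m)^{O(1)}$ rounds.

Indeed, (1) gives the asymmetric LLL criterion with constant slack, using the weights $2\Pr(A_v)$. So the parallel Moser–Tardos algorithm takes polylogarithmically many rounds. By [GHK, RG], every polylogarithmic randomized algorithm for a locally checkable problem has a polylogarithmic deterministic counterpart.

The next lemma is the standard device of lying about the size of the graph [CKP].

**Lemma 6.** Let $\mathcal K$ be a class of ordinary instances closed under deleting nodes, and let $m$ exceed a suitable absolute constant. Suppose a deterministic algorithm solves, in $T\ge1$ rounds, all instances in $\mathcal K$ with at most $m$ nodes and identifiers in $[m^3]$. Then every instance in $\mathcal K$ whose balls of radius $2T+4$ have at most $m$ nodes can be solved deterministically in $O(T\log^*L)$ rounds.

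*Proof.* Color the $(2T+4)$-th power of the graph with at most $m^3$ colors, and run the algorithm with the colors as identifiers.

Fix a node $v$. The ball of radius $T+2$ around $v$ induces an instance in $\mathcal K$ with at most $m$ nodes and distinct identifiers. The nodes of $\Gamma(v)$ have the same $T$-round views there as in the whole instance. So their outputs are consistent and avoid $A_v$. ∎

## 3. The rounding lemma

Suppose some nodes $u$ must each choose a sign $z_u\in\{\pm1\}$. Consider a function
$$P(z)=\sum_t w_t\prod_{u\in S_t}(1+a_{t,u}z_u),\qquad w_t\ge0,\quad |a_{t,u}|\le1 .$$
Its mean under independent uniform signs is $\sum_tw_t$.

**Lemma 7.** Suppose that:

- each $S_t$ has at most $N$ nodes, at pairwise distances at most $R$;
- each node knows the terms in which it appears;
- a proper coloring of $G^R$ with $Q\ge2$ colors is given.

Then for any $\delta\in(0,1]$, a deterministic algorithm with $O(NR\,\delta^{-4}\log^3Q)$ rounds finds signs $z$ with
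$$P(z)\le e^{\delta N}\sum_tw_t .$$

Fixing one color class at a time would take $Q$ steps. Instead, we make each sign the majority of many votes, cast at different times. Within any one term, few votes are simultaneous, and the term treats those votes as adversarial.

*Proof.* Let $\ell=\lceil\log(Q+2)\rceil$. Let $F$ be the least odd integer with $F\ge(6\ell/\delta)^2$, and let $M=\lceil2eNF/\ell\rceil$.

**The schedule.** Given $h:[Q]\times[F]\to[M]$ and $S\subseteq[Q]$, say that $(x,i)\in S\times[F]$ *collides in $S$* if $h(x,i)=h(x',i)$ for some $x'\in S\setminus\{x\}$. We claim that some $h$ has at most $2\ell N$ colliding pairs in every set $S$ of size at most $N$.

Choose $h$ uniformly at random and fix $S$. Call $(x,i)$ a *repeat* if $h(x,i)=h(x',i)$ for some $x'<x$ in $S$. Expose the values in increasing order of $x$. Each pair is then a repeat with conditional probability at most $N/M$. So the probability of at least $\ell N$ repeats is at most
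$$\binom{NF}{\ell N}\Big(\frac NM\Big)^{\ell N}\le\Big(\frac{eFN}{\ell M}\Big)^{\ell N}\le2^{-\ell N}.$$
There are at most $(Q+1)^N<2^{\ell N}$ sets $S$. Also, the number of colliding pairs is at most twice the number of repeats. This proves the claim. All nodes use the lexicographically first such $h$.

Node $u$, of color $x$, casts votes $y_{u,1},\dots,y_{u,F}\in\{\pm1\}$ and lets $z_u$ be their majority. It casts $y_{u,i}$ in the time slot $(i,h(x,i))$. There are $FM=O(N\ell^3\delta^{-4})$ slots.

**An upper bound on $P$.** Fix a term $t$. The nodes of $S_t$ have distinct colors, so we identify $S_t$ with a subset of $[Q]$. For $u\in S_t$, let $c_{t,u}$ be the number of votes of $u$ that collide in $S_t$. Let $\sigma_{t,u}$ be the sum of its other votes. Define
$$g_{t,u}=\begin{cases}1+a_{t,u}\operatorname{sign}(\sigma_{t,u})&\text{if }|\sigma_{t,u}|>c_{t,u},\\ 2&\text{otherwise,}\end{cases}
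\qquad\quad \Psi=\sum_tw_t\prod_{u\in S_t}g_{t,u}.$$
In the first case $z_u=\operatorname{sign}(\sigma_{t,u})$. Hence $0\le1+a_{t,u}z_u\le g_{t,u}$ always holds, and so $P(z)\le\Psi$.

Let the votes be independent and uniform, and write $c=c_{t,u}$. By symmetry,
$$\mathbb E\,g_{t,u}=1+\Pr(|\sigma_{t,u}|\le c).$$
This probability is at most $3c/\sqrt F$:

- If $c=0$, it is zero because $F$ is odd.
- If $1\le c\le F/2$, at most $c+1\le2c$ values in $[-c,c]$ have the right parity. Each has probability at most $(F-c)^{-1/2}\le\sqrt{2/F}$.
- If $c>F/2$, the claimed bound exceeds 1.

The factors for different $u$ are independent, and $\sum_uc_{t,u}\le2\ell N$. Therefore
$$\mathbb E\Psi\le e^{6\ell N/\sqrt F}\sum_tw_t\le e^{\delta N}\sum_tw_t .$$

**Casting the votes.** A summand of $\Psi$ involves only votes that do not collide in its set $S_t$. So it involves *at most one vote from each slot*.

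Process the slots in order. In each slot, every voter considers the summands that involve its current vote. It picks the value that minimizes their total conditional expectation, given that value and the votes of earlier slots.

Different voters of a slot consider disjoint sets of summands, and no summand is affected by two of them. Hence the conditional expectation of $\Psi$ does not increase. A voter needs only the earlier votes within distance $R$, so a slot takes $R$ rounds. At the end, $P(z)\le\Psi\le\mathbb E\Psi$. ∎

## 4. Proof of Theorem 1

Set $p=\Lambda^{-18}$ and $\theta=\Lambda^{-5}$ in part (a). Set $p=\Lambda^{-30}$ and $\theta=\Lambda^{-19}$ in part (b). Color $G^2$ with $O(\Lambda^4)$ colors, so that each $\Gamma(v)$ contains at most one node of each color.

### 4.1 Reduction to fair bits

Let $b=\lceil\log(\Lambda^3/p^2)\rceil$, and go through the colors in order. Each node $u$ of the current color replaces the distribution of $X_u$ by the uniform distribution on a list of $2^b$ values, repetitions allowed. It chooses the list so that $\Pr(A_v)$ increases by at most $p/\Lambda$ for each $v\in\Gamma(u)$.

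Such a list exists. For a list of independent samples, Chebyshev's inequality bounds the failure probability for one $v$ by $\Lambda^2/(4p^22^b)\le1/(4\Lambda)$, and there are at most $\Lambda$ such $v$.

After $O(\Lambda^4)$ rounds, each $X_u$ is a function of $b$ fair bits, and every event has probability at most $2p$. This step does not use finiteness of the ranges. Theorem 1 therefore holds for arbitrary independent variables.

### 4.2 The freezing process

Let $q_v$ be the probability of $A_v$ conditional on the bits set so far. Call $v$ *dangerous* if $q_v\ge\theta$. Initially no node is dangerous.

The process has one stage for each pair of a color and an index $j\in[b]$, for a total of $K=\Lambda^{O(1)}$ stages. In such a stage, a node $u$ of that color is *active* if $\Gamma(u)$ contains no dangerous node. Each active node sets its $j$-th bit, which we view as a sign $z_u$. We specify below how the signs are chosen.

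Each $\Gamma(v)$ contains at most one active node $u$. If there is one, the stage changes $q_v$ by
$$q_v\longmapsto q_v(1+a_vz_u),\qquad|a_v|\le1,\tag{2}$$
because $q_v$ is the average of its two possible new values. Once $v$ is dangerous, $q_v$ never changes again. Thus $q_v<2\theta$ throughout.

Let $D$ be the final set of dangerous nodes. Let $H$ be the subgraph of $G$ induced by the nodes within distance 2 of $D$. Every node with an unset bit is within distance 1 of $D$. So for $v\notin H$ all relevant bits are set, and $q_v<1$ forces $q_v=0$. What remains is a node-form instance on $H$ with probabilities below $2\theta$.

### 4.3 Witnesses

An *$(N,R)$-witness* is a set of $N$ nodes that is connected in $G^9$ and whose pairwise distances in $G$ lie in $[3,R]$. We allow $R=\infty$.

In a graph of maximum degree $\Delta$, each node lies in at most $(e\Delta)^N$ connected sets of size $N$. So there are at most $n\Lambda^{10N}$ witnesses.

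**Lemma 8.** Suppose a connected set $U$ in $H$ has at least $\Lambda^4N$ nodes, at pairwise distances at most $R-4$ in $G$. Then $D$ contains an $(N,R)$-witness.

*Proof.* Among the dangerous nodes within distance 2 of $U$, choose a maximal set $I$ with pairwise distances at least 3. These distances are at most $R$.

Each $w\in U$ is within distance 4 of some node $\iota(w)\in I$, so $|I|\ge N$. Adjacent nodes of $U$ have images at distance at most 9. Every node of $I$ is within distance 6 of some image. Thus $I$ is connected in $G^9$, and it has a connected subset of size $N$. ∎

Define the potential
$$\Phi=\sum_{I\text{ an }(N,R)\text{-witness}}\ \prod_{v\in I}q_v .$$
Initially $\Phi\le n(2p\Lambda^{10})^N$. If $D$ contains a witness, then $\Phi\ge\theta^N$ at the end.

For a witness $I$, the sets $\Gamma(v)$ with $v\in I$ are disjoint. By (2), the value of $\Phi$ after a stage is therefore a function $P(z)$ of the form in Section 3. The sum of its weights is the value of $\Phi$ before the stage. Each of its terms involves at most $N$ nodes, at pairwise distances at most $R+2$.

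### 4.4 The deterministic algorithm

We may assume that $G$ is connected. Let $N=\lceil\log n\rceil$ and $m=\Lambda^4N$. Let $T=(\log m)^{O(1)}$ be the running time in Fact 5, and put $R=4(2T+4)+4$.

Color $G^{R+2}$ with $Q$ colors, where $\log Q=O(R\log\Lambda)$. In each stage, the active nodes learn their terms in $O(R)$ rounds. They then choose their signs by Lemma 7 with $\delta=1/K$. After all $K$ stages,
$$\Phi\le e^N\,n\,(2\Lambda^{-8})^N\le n\Lambda^{-6N}=n\Lambda^{-N}\theta^N<\theta^N,$$
where we used $2e\le\Lambda^2$. So $D$ contains no $(N,R)$-witness.

The remaining instance is an ordinary instance on $H^2$. It satisfies (1), since $2\theta\Lambda^2\le2/27$. A ball of radius $2T+4$ in $H^2$ is connected in $H$ and has diameter at most $R-4$ in $G$. By Lemma 8 it has fewer than $m$ nodes. Lemma 6 therefore solves the remaining instance.

The total number of rounds is
$$O\big(K\cdot NR\,K^4(R\log\Lambda)^3+R\log^*L\big).$$
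Since $K=\Lambda^{O(1)}$ and $R=(\log\Lambda+\log\log n)^{O(1)}$, this proves part (a).

### 4.5 The randomized algorithm

Run the freezing process with independent uniform signs. For the analysis take $R=\infty$ and $N=\lceil2(\gamma+1)\log n\rceil$.

Now $\Phi$ is a martingale. By Markov's inequality, $D$ contains a witness with probability at most
$$n(2p\Lambda^{10}/\theta)^N\le n(2/3)^N\le n^{-\gamma}.$$
Otherwise, by Lemma 8, every component of $H$ has fewer than $n'=\Lambda^4N$ nodes.

The remaining probabilities are below $2\theta\le\Lambda^{-18}$. Apply part (a) to $H$, with the size bound $n'$ and the original identifiers. This takes
$$\Lambda^{O(1)}(\log n'+\log^*n)(\log\log n')^{O(1)}$$
rounds, which proves part (b). ∎

## 5. Proof of Theorem 2

In this section, constants may depend on $d$ and $\varepsilon$. The proof has three steps.

1. We reduce to avoiding a family of *tests* whose total probability at each node is very small (§5.1).
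2. We show that this family can be shattered (§5.2 and §5.3).
3. We apply Theorem 1 to the failure events of the resulting algorithm (§5.4).

### 5.1 From Shearer's criterion to tests

A *pyramid* is a finite directed acyclic graph with a unique sink and with elements labeled by nodes of $V$. Two elements are joined by an arc exactly when their labels are equal or adjacent in $G_0$. Pyramids are counted up to label-preserving isomorphism. They are the single-sink witness DAGs of [HH].

Write $x^\tau$ for the product of $x_v$ over the labels of $\tau$, with multiplicity. Let $\Gamma_0(v)$ be the closed neighborhood of $v$ in $G_0$.

**Fact 9** [Vie, KS, SS]. Shearer's region is closed under decreasing coordinates. The identity
$$\sum_{\tau\text{ with sink labeled }v}x^\tau=\frac{x_vZ_{V\setminus\Gamma_0(v)}(x)}{Z_V(x)}=-x_v\frac{\partial}{\partial x_v}\ln Z_V(x)\tag{3}$$
holds for formal power series, and also numerically for $x$ in Shearer's region.

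Let $\mathbf p=(\Pr(A_v))_v$, and define $\eta>0$ by $(1+\eta)^2=1+\varepsilon$.

**Lemma 10.** For every $v$ and $s$, the pyramids that contain the label $v$ and have between $s$ and $\Lambda s$ elements satisfy
$$\sum_\tau\mathbf p^\tau\le\Lambda s\,\eta^{-1}(1+\eta)^{-s}.$$

*Proof.* Take $x=(1+\eta)\mathbf p$. Multiplying the coordinate $x_v$ by $1+\eta$ keeps the vector in Shearer's region. It also decreases $Z_V$ by $\eta x_vZ_{V\setminus\Gamma_0(v)}(x)$. So the quantity in (3) is at most $1/\eta$. It follows that the pyramids with sink label $v$ and at least $s$ elements have total $\mathbf p$-weight at most $\eta^{-1}(1+\eta)^{-s}$.

Let $c_\alpha$ be the coefficient of $x^\alpha$ in $-\ln Z_V$. By (3), exactly $\alpha_vc_\alpha$ pyramids have label multiplicities $\alpha$ and sink label $v$. So $|\alpha|c_\alpha$ pyramids have multiplicities $\alpha$ in all. If $\alpha_v\ge1$ and $|\alpha|\le\Lambda s$, the second count is at most $\Lambda s$ times the first. ∎

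Fix a large constant $s$ and put $k=\Lambda^2s$. Give each original variable a list of $\Lambda s+1$ independent copies. Let $Y_u$ consist of the lists of the variables that $u$ holds in node form, and let $\pi_u$ be its distribution.

Given a pyramid $\tau$, take its elements in a topological order. Let each element read the next unread copy of each of its variables. Say that $\tau$ *holds* if the event of every element occurs on the values that element reads.

This does not depend on the order. In the standard case, elements that share a variable are comparable. In the lopsided case, elements that demand different values of a variable are comparable. Since no copy is read twice, $\tau$ holds with probability $\mathbf p^\tau$.

A *test* is a pyramid with between $s$ and $\Lambda s$ elements. We identify it with the event that it holds. Its *support* $S_\tau$ is the union of $\Gamma(v)$ over its labels $v$. The support is connected, has at most $k$ nodes, and carries all variables on which the test depends.

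We write $\tau\ni u$ for $u\in S_\tau$, and say that two tests *overlap* if their supports meet. Each node lies in a bounded number of tests. By Lemma 10, for large $s$,
$$\sum_{\tau\ni u}\Pr(\tau)\le k^{-14}\qquad\text{for every }u.\tag{4}$$

**Lemma 11.** Given values of $Y$ for which no test holds, the original instance can be solved deterministically in $O(\log^*n)$ rounds.

*Proof.* Color $G$ with a constant number of colors. Start with the first copy of every variable, and perform $s$ sweeps through the colors. On its turn, an event that currently occurs is *resampled*: each of its variables advances to its next copy.

Draw an arc from each resampling to every later one whose label is equal or adjacent in $G_0$. The pyramid of a resampling consists of it and all resamplings from which it can be reached.

*Each such pyramid holds.* In the standard case, every element reads the values it actually saw. In the lopsided case, fix a variable. Let $b_1,b_2,\dots$ be the resamplings involving it, so that $b_i$ demands the value $\xi_i$ of its $i$-th copy. Let $b_j$ be the last of them in the pyramid. Let $i<j$ be the last index with $\xi_i\ne\xi_j$, or $i=0$ if there is none.

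If $i>0$, then $b_i$ is in the pyramid, because it disagrees with $b_j$. So is every earlier $b_{i'}$, because it disagrees with $b_i$ or with $b_j$. The remaining members all demand the value $\xi_{i+1}=\dots=\xi_j$. Hence the demanded values form a prefix of the list, as required.

*No resampling occurs in sweep $s$.* Suppose $A_v$ is resampled in sweep $t\ge2$. Either it was resampled in sweep $t-1$, or it was false on that turn and a neighbor in $G_0$ has been resampled since. By induction on time, its pyramid has at least $t$ elements.

So a resampling in sweep $s$ would give a pyramid with at least $s$ elements. Take an earliest resampling with such a pyramid, and let $v$ be its label. Its pyramid consists of it and the pyramids of the latest earlier resamplings of the nodes in $\Gamma_0(v)$. It therefore has at most $1+\Lambda(s-1)$ elements. This is a test that holds, a contradiction.

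Since nothing is resampled in sweep $s$, the final assignment avoids all events. ∎

### 5.2 Shattering the tests

**Proposition 12.** For large $s$, a randomized algorithm with $O(\log^*n)$ rounds computes new distributions $\pi'_u$ for the variables $Y_u$ and a set $W\subseteq V$ with the following properties. Here $\Pr'$ denotes the product of the $\pi'_u$.

(i) For every $u$, we have $\sum_{\tau\ni u}\Pr'(\tau)\le1/(8k)$.

(ii) If $S_\tau\not\subseteq W$, then $\pi'_u$ is a point mass for all $u\in S_\tau$, and $\Pr'(\tau)=0$.

(iii) There is a constant $c>0$ such that, for all $v$ and $m$, the node $v$ lies in a component of $G[W]$ with at least $m$ nodes with probability at most $2^{-cm}$.

We describe the algorithm and prove (i) and (ii) here. Property (iii) is proved in §5.3.

For an assignment $y$ and $r\in[0,1]$, let $P_{y,r}$ be the product distribution with factors $(1-r)\delta_{y_u}+r\pi_u$, where $\delta_{y_u}$ is the point mass at $y_u$. Define
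$$\varphi_\tau(y)=\sum_{j=1}^kP_{y,\,j/(k+1)}(\tau),\qquad f_u(y)=\sum_{\tau\ni u}\varphi_\tau(y).$$
The function $\varphi_\tau$ depends only on the values on $S_\tau$. Its mean under the original distributions is $k\Pr(\tau)$.

**First phase: make $f_u$ small almost everywhere.** Put $J=k^4$ and $\lambda=k^7$. Color the tests with a constant number of colors so that overlapping tests get different colors. Sample $y$ from the original distributions, and mark every test *pending*.

Perform $J$ sweeps through the colors. On its turn, a pending test $\tau$ is *examined*: it *fires* with probability $1-e^{-\lambda\varphi_\tau(y)}$, where $y$ is the current assignment.

- If $\tau$ fires, resample $y_u$ from $\pi_u$ for all $u\in S_\tau$. Mark all tests overlapping $\tau$ as pending, including $\tau$ itself.
- If $\tau$ does not fire, it ceases to be pending.

From now on, $y$ denotes the final assignment. Call $u$ *overloaded* if $f_u(y)>k^{-2}$, and let $\mathcal O$ be the set of overloaded nodes.

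**Second phase: re-randomize gradually around $\mathcal O$.** Define
$$j_u=\max\Big\{0,\;k-\Big\lfloor\frac{\operatorname{dist}(u,\mathcal O)}k\Big\rfloor\Big\},\qquad
\pi'_u=\Big(1-\frac{j_u}k\Big)\delta_{y_u}+\frac{j_u}k\,\pi_u .$$
Let $W$ be the set of nodes within distance $k^2+k$ of $\mathcal O$. Apart from the coloring, both phases take a constant number of rounds.

*Proof of (i).* Supports have diameter less than $k$. If $u\in\mathcal O$, every test containing $u$ therefore has the original distributions on its whole support, and (4) applies.

For any test $\tau$, there is $j\in\{0,\dots,k-1\}$ such that $j_w\in\{j,j+1\}$ for all $w\in S_\tau$. For these $w$ we have, as measures,
$$\pi'_w\le\frac{k-j}k\,\delta_{y_w}+\frac{j+1}k\,\pi_w
=\Big(1+\frac1k\Big)\Big(\frac{k-j}{k+1}\,\delta_{y_w}+\frac{j+1}{k+1}\,\pi_w\Big).$$
Hence $\Pr'(\tau)\le(1+1/k)^k\varphi_\tau(y)\le e\,\varphi_\tau(y)$. For $u\notin\mathcal O$, the sum in (i) is thus at most $ek^{-2}\le1/(8k)$.

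*Proof of (ii).* If $S_\tau\not\subseteq W$, all nodes $w\in S_\tau$ are at distance more than $k^2$ from $\mathcal O$, so $j_w=0$. Thus $\Pr'(\tau)\in\{0,1\}$, and (i) excludes the value 1.

### 5.3 Proof of Proposition 12(iii)

Generate the first phase from two independent sources of randomness. Each node $u$ has a stack of independent samples from $\pi_u$. Each *pair* $(\tau,t)$, with $t\in[J]$, has a uniform variable $U_{\tau,t}\in[0,1]$. When examined in sweep $t$, the test fires if $U_{\tau,t}<1-e^{-\lambda\varphi_\tau}$. In that case we call the pair a *firing*.

Two pairs overlap if their tests do. A *cluster* is a connected component of the set of firings under overlap. It is *large* if it has at least $J$ members.

A firing in sweep $t\ge2$ is preceded by an overlapping firing in sweep $t-1$ or $t$, since its test was pending. So every firing in sweep $J$ lies in a large cluster.

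Call a node *unlucky* if it is overloaded and at distance more than $k$ from the supports of all large clusters. Give the pair $(\tau,t)$ the weight $w(\tau,t)=\lambda k\Pr(\tau)$.

**Lemma 13.** Let $\mathcal C$ be a set of pairs and $A$ a set of nodes. Suppose that no test contains two nodes of $A$, and that no test in $\mathcal C$ contains a node of $A$. Then
$$\Pr\big(\mathcal C\text{ is a union of clusters and all nodes of }A\text{ are unlucky}\big)\le2^{-J|A|}\prod_{(\tau,t)\in\mathcal C}w(\tau,t).$$

*Proof.* Suppose $\mathcal C$ is a union of clusters. Then it contains every firing that overlaps one of its members. So $\mathcal C$ alone determines which stack entries each member sees, and different members see disjoint entries.

Let $\mathcal E$ be the event that $U_{\tau,t}\le\lambda\varphi_\tau$ for all members of $\mathcal C$, with $\varphi_\tau$ evaluated on these entries. This event is necessary for $\mathcal C$ to be a union of clusters. By independence, $\Pr(\mathcal E)\le\prod_{\mathcal C}w(\tau,t)$.

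Now condition on all stacks, and on all $U_{\tau,t}$ with $S_\tau\cap A=\emptyset$. This determines $\mathcal E$. For $u\in A$, let $\Xi_u$ be a product with one factor for each examination of a test containing $u$. The factor is $1/2$ if the test fires. Otherwise it is $e^{x/2}$, where $x$ is the value of $\lambda\varphi_\tau$ at that moment.

Each such examination uses a fresh uniform variable. Given the past, its factor has mean
$$e^{-x/2}+\tfrac12(1-e^{-x})=1-\tfrac12(1-e^{-x/2})^2\le1 .$$
No examination contributes to two nodes of $A$. Hence $\prod_{u\in A}\Xi_u$ has conditional mean at most 1.

Suppose $u$ is unlucky. The firings containing $u$ lie in one cluster, which is not large, so there are fewer than $J$ of them. Moreover, no test containing $u$ overlaps a firing of sweep $J$. So no such test is pending at the end. This means that its last examination saw the final values and did not fire. Therefore
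$$\Xi_u\ge2^{-J}e^{\lambda f_u(y)/2}\ge2^{-k^4}e^{k^5/2}\ge2^J .$$
By Markov's inequality, all nodes of $A$ are unlucky with conditional probability at most $2^{-J|A|}$. ∎

**Pieces.** A *piece* $P$ is one of the following objects.

- A single node. Its size is $|P|=J$, its weight is $w(P)=2^{-J}$, and its support is the node.
- A connected set of at least $J$ pairs. Its size is the number of pairs, its weight is the product of their weights, and its support is the union of their supports.

In both cases the support has at most $k|P|$ nodes.

By (4), the pairs containing a given node have total weight at most $J\lambda k\cdot k^{-14}=k^{-2}$. So the pairs overlapping a given pair have total weight at most $1/k$.

A connected set of $j$ pairs whose support contains $u$ has a spanning tree rooted at a pair containing $u$. There are at most $4^j$ rooted plane trees with $j$ vertices. These sets therefore have total weight at most $(4/k)^j\le2^{-j}$. Including single nodes, the pieces of size $j$ whose support contains $u$ have total weight at most $2\cdot2^{-j}$.

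Put $\rho=k^2+2k$. Call two pieces *near* if their supports are within distance $2\rho+1$. Since $J=k^4$, for large $k$ and every node $u$ we have
$$\sum_{P:\ \operatorname{dist}(u,P)\le2\rho+1}w(P)\,2^{|P|/2}\le\Lambda^{2\rho+1}\sum_{j\ge J}2\cdot2^{-j/2}\le\frac1{8k}.\tag{5}$$

**Summing over connected families.** Let $\widetilde w(P)=w(P)2^{|P|/4}$. Consider rooted trees of pieces in which the children of each piece are distinct and near it. The weight of a tree is the product of $\widetilde w$ over its pieces. Let $T_i(P)$ be the total weight of the trees with root $P$ and depth at most $i$.

We claim that $T_i(P)\le w(P)2^{|P|/2}$. This is clear for $i=0$. By induction and (5),
$$T_{i+1}(P)=\widetilde w(P)\prod_{P'\text{ near }P}\big(1+T_i(P')\big)\le\widetilde w(P)\,e^{|P|/8}\le w(P)\,2^{|P|/2}.$$

Consider the families $\mathcal P$ of pieces that are connected under nearness and have a member within distance $\rho$ of $v$. Each has a spanning tree rooted at such a member. Applying (5) once more gives
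$$\sum_{\mathcal P}\ \prod_{P\in\mathcal P}w(P)\,2^{|P|/4}\le1.\tag{6}$$

**Conclusion.** In an execution, select the following pieces: all large clusters, and a maximal set of unlucky nodes at pairwise distances at least $k$. Every overloaded node is within distance $k$ of a selected piece. So every node of $W$ is within distance $\rho$ of one.

Suppose the component of $v$ in $G[W]$ has at least $m$ nodes. The selected pieces within distance $\rho$ of this component form a family $\mathcal P$ as in (6). Their total size is at least $m/(k\Lambda^\rho)$.

The pieces of this family are disjoint, and its pairs and single nodes satisfy the hypotheses of Lemma 13. So any fixed family arises in this way with probability at most $\prod_{P\in\mathcal P}w(P)$. By (6), the total probability is at most $2^{-m/(4k\Lambda^\rho)}$. This proves (iii) and completes the proof of Proposition 12. ∎

### 5.4 Reduction to Theorem 1

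For a parameter $m$, consider the following randomized algorithm $\mathcal A_m$ for choosing $Y$.

Run Proposition 12. Nodes whose new distribution is a point mass keep that value. The tests with support in $W$ form an ordinary instance under $\Pr'$, in which overlapping tests are adjacent. This instance satisfies (1), by property (i) and because supports have at most $k$ nodes. Each of its tests lies in one component of $G[W]$.

A component with fewer than $m$ nodes contains $O(m)$ tests. By Fact 5 and Lemma 6, all such components can be solved in $(\log m)^{O(1)}\log^*n$ rounds. Run this algorithm everywhere for that many rounds, using default values wherever it gives no answer.

Let $B_u$ be the event that some test containing $u$ holds for the output of $\mathcal A_m$. By (ii) and (iii),
$$\Pr(B_u)\le2^{-cm}.$$
The event $B_u$ depends only on the random choices of nodes within distance $t=O\big((\log m)^{O(1)}\log^*n\big)$ of $u$. So the events $B_u$ form a node-form instance on $G^t$, whose variables are the random choices of $\mathcal A_m$. Its degree is at most $d'=\Lambda^t-1$.

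Take $m=\lceil C_1(\log^*n)^2\rceil$ for a large constant $C_1$. Then $t=O\big(\sqrt m\,(\log m)^{O(1)}\big)$, and so
$$2^{-cm}\le\Lambda^{-30t}=(d'+1)^{-30}.$$
Either part of Theorem 1 now finds choices for which no $B_u$ occurs. Running $\mathcal A_m$ with these choices gives values of $Y$ for which no test holds. Lemma 11 then solves the original instance.

The larger degree and the simulation of $G^t$ on $G$ together multiply the running time by
$$t\,\Lambda^{Ct}=2^{O((\log^*n)^2)}=O(\log\log\log n).$$
This factor is absorbed in both bounds, which proves Theorem 2. ∎

## 6. Proof of Corollary 3

Chang and Pettie [CP] show that an $o(\log n)$-round randomized algorithm for a locally checkable labeling problem yields a constant-round reduction to the LLL. The resulting instance has bounded degree and satisfies any prescribed polynomial criterion. Its variables are the random bits of the algorithm, run with a large constant in place of $n$, and its events are the local failures.

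The reduction itself uses no randomness. So Theorem 1 gives the upper bounds $\widetilde O(\log n)$ and $\widetilde O(\log\log n)$.

By the gap theorems of [CKP], a problem that is not solvable deterministically in $O(\log^*n)$ rounds needs $\Omega(\log n)$ deterministic rounds and $\Omega(\log\log n)$ randomized rounds. ∎
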